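# Stable finiteness and the MF property for crossed products of nuclear C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a free group $F$ act on a separable nuclear C\*-algebra $A$ whose quotients by invariant ideals satisfy the UCT. We prove that $A\rtimes_rF$ is MF if and only if it is stably finite, and we characterize this in the Cuntz semigroup of $A$. There is no hypothesis on real rank, minimality or traces. The equivalence extends to amenable-by-virtually-free groups. In particular, every stably finite separable type I C\*-algebra is quasidiagonal, as is every stably finite crossed product of a separable commutative C\*-algebra by a countable amenable group.

## 1. Introduction

A separable C\*-algebra is *MF* if it embeds in the norm ultrapower $\mathcal Q_\omega$ of the universal UHF algebra. MF algebras are stably finite, and a nuclear algebra is MF exactly when it is quasidiagonal. Blackadar and Kirchberg [BK] asked whether stable finiteness implies MF, in particular for nuclear algebras.

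### Known results

For reduced crossed products by a free group $F$, this implication was known in the following cases.

* Pimsner [Pi] treated $C(X)\rtimes\mathbb Z$, and Brown [Br] treated actions of $\mathbb Z$ on AF algebras.
* Kerr and Nowak [KN] treated $C(X)\rtimes_rF$ when $X$ is zero-dimensional or the action is minimal. Rainone [Ra] treated actions of $F$ on AF algebras.
* Rainone and Schafhauser [RS, Theorem 1.1] treated ASH algebras of real rank zero, and gave a criterion in $K_0$.
* Schafhauser [S1, §6] treated nuclear UCT algebras with a faithful invariant tracial state, and hence minimal actions on unital nuclear UCT algebras.

For the trivial group, quasidiagonality is known for residually stably finite type I algebras [Sp], for certain extensions [BD], and for nuclear UCT algebras with a faithful trace [TWW]. The traceless exact case is settled in [Ga]. Schafhauser's survey of November 2026 [S2, §2] lists as open whether all stably finite type I algebras are quasidiagonal.

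### New results

Let $F$ act on a unital C\*-algebra $B$. For $y,z\in\mathrm{Cu}(B)$, write $z\preceq y$ if there are $n\ge0$, $g_j\in F$ and $x_j'\ll x_j$ in $\mathrm{Cu}(B)$ with
$$z+\sum_{j=1}^n g_j\cdot x_j\le y+\sum_{j=1}^n x_j'.\tag{1}$$
Call the action *incompressible* if $z\preceq0$ implies $z=0$. For a nonunital algebra, apply this definition to its unitization.

**Theorem A.** *Let a countable free group $F$, possibly trivial or cyclic, act on a separable nuclear C\*-algebra $A$. Suppose that $A/I$ satisfies the UCT for every invariant ideal $I$. The following are equivalent:*

1. *$A\rtimes_rF$ is MF;*
2. *$A\rtimes_rF$ is stably finite;*
3. *the action is incompressible.*

The hypothesis holds for minimal actions on nuclear UCT algebras. By [Da], it also holds for every action on a separable locally type I algebra, and so on any separable ASH algebra.

If $A$ has real rank zero, any relation $x'\ll x$ can be interpolated by the class of a projection. Condition (3) then says that no nonzero projection has its $K_0$-class in the subgroup generated by the elements $x-g\cdot x$. Thus Theorem A contains the equivalences of [RS, Theorem 1.1]. The further assertion there, that all traces on the crossed product are MF, was already extended to locally type I algebras in [S1, Corollary 6.4].

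**Theorem B.** *Let $G$ be a countable group with an amenable normal subgroup $N$ such that $G/N$ is virtually free, possibly finite. Let $G$ act on a separable nuclear C\*-algebra $A$. Suppose that $(A/I)\rtimes N$ satisfies the UCT for every $N$-invariant ideal $I$. Then $A\rtimes_rG$ is MF if and only if it is stably finite.*

*The UCT hypothesis holds if $A$ is type I. It also holds if $A$ is locally type I and $N$ is torsion-free.*

**Corollary C.** *Stable finiteness is equivalent to quasidiagonality for:*

* *separable nuclear C\*-algebras all of whose quotients satisfy the UCT, including all separable type I algebras;*
* *$C_0(X)\rtimes G$, for any action of a countable amenable group on a second countable locally compact Hausdorff space;*
* *$A\rtimes\mathbb Z^d$, for any action on a separable ASH algebra.*

*In particular, a positive solution of the UCT problem would imply that every separable, nuclear, stably finite C\*-algebra is quasidiagonal.*

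We do not claim AF embeddability.

### Method

Incompressibility gives a complete chain of invariant ideals with a special trace across each gap (§3). We measure the failure of finite-dimensional approximation of $A/I$ by a number $\mu(I)$, and control $\mu$ at limit points of the chain (§4). Errors combine by a maximum rather than a sum, so they do not accumulate along the chain. We then show that $\mu$ does not increase across a gap (§§5–6).

Section 4 develops the idea behind Voiculescu's homotopy invariance theorem [Vo]. It uses strong\* approximation of representations, as in Shulman's description of MF algebras [Sh]. Trivializing an extension by killing its index comes from [Sp, BD]. Section 5 adapts Schafhauser's trace-kernel method [S1].

## 2. Conventions and quoted results

Ideals are closed and two-sided. Representations may be degenerate. We write $\mathbb K$ for the compact operators, $C^+$ for the forced unitization, and $\mathcal R^\omega$ for the tracial ultrapower of the hyperfinite II$_1$ factor.

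For a stable algebra $D$, direct sums in $M(D)$ are formed using isometries, and $\equiv$ means equality modulo $D$. A *Cuntz pair* is a pair of \*-homomorphisms $\phi\equiv\psi:C\to M(D)$. We write $\phi\approx_D\psi$ if $\psi$ is a point-norm limit of maps $\mathrm{Ad}(y)\phi$, with $y$ a unitary in $1+D$. A representation $\phi$ is *absorbing* if for every \*-homomorphism $\gamma:C\to M(D)$ there are unitaries $U_n\in M(D)$ such that $\mathrm{Ad}(U_n)(\phi\oplus\gamma)\equiv\phi$ and $\mathrm{Ad}(U_n)(\phi\oplus\gamma)\to\phi$ in point-norm.

We use basic properties of the Cuntz semigroup [CEI, ERS], including the correspondence between its ideals and those of the algebra. We also use the following results. In (Q3)–(Q6), $C$ is separable and nuclear, and $D$ is $\sigma$-unital and stable.

**(Q1)** [RS, Corollary 3.11], based on [HT]. The algebra $A\rtimes_rF$ is MF if the following holds. For every finite $\Omega\subset A$, every $\varepsilon>0$, and automorphisms $\alpha_1,\dots,\alpha_r$ given by finitely many free generators, there are a \*-linear map $\phi:A\to M_n$ and unitaries $u_i\in M_n$ such that
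$$\|\phi(ab)-\phi(a)\phi(b)\|,\qquad \|u_i\phi(a)u_i^*-\phi(\alpha_i a)\|,\qquad \big|\|\phi(a)\|-\|a\|\big|$$
are less than $\varepsilon$ for $a,b\in\Omega$.

**(Q2)** [ERS, §4], [Ha], [BlK, Remark 2.29]. A *functional* on $\mathrm{Cu}(J)$ is a map to $[0,\infty]$ preserving zero, addition, order and suprema of increasing sequences. If $J$ is exact, every functional is the dimension function $d_\tau$ of a unique lower semicontinuous trace $\tau$.

**(Q3)** [RoS]. Suppose $C$ satisfies the UCT, $K_1(D)=0$ and $K_0(D)$ is divisible. Then the natural maps
$$KK(C,D)\to\mathrm{Hom}(K_0(C),K_0(D)),\qquad \mathrm{Ext}(C,D)\to\mathrm{Hom}(K_1(C),K_0(D))$$
are isomorphisms. Every $KK$-class is represented by a Cuntz pair.

**(Q4)** [DE, §3]. If a Cuntz pair has $[\phi,\psi]=0$ in $KK(C,D)$, then $\phi\oplus\gamma\approx_D\psi\oplus\gamma$ for some \*-homomorphism $\gamma:C\to M(D)$.

**(Q5)** (Voiculescu, Kasparov [Ka].) A faithful representation $C\to B(\ell^2)$ of infinite multiplicity, with infinite-dimensional null space, is absorbing as a map into $M(D_0\otimes\mathbb K)$ for every unital $D_0$.

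**(Q6)** Let $D$ be separable, and let $\Theta:C\to M(D)/D$ be a \*-homomorphism whose unital extension $\Theta^+$ to $C^+$ is injective. Suppose $\Theta^+$ is *purely large*: for every positive $x\notin D$ in the preimage of $\Theta^+(C^+)$, the algebra $\overline{xDx}$ contains a stable subalgebra that is full in $D$. Then $\Theta$ is an absorbing extension [EK, Theorem 6], and the following hold.

* If $[\Theta]=0$ in $\mathrm{Ext}(C,D)$, then $\Theta$ lifts to a \*-homomorphism $C\to M(D)$. Every such lift is absorbing [CGSTW, §5].
* Given a lift $\Phi_0$ and $\kappa\in KK(C,D)$, there is a lift $\Phi$ with $[\Phi,\Phi_0]=\kappa$ ([S1, Proposition 2.6], [CGSTW, §5]).
* Two lifts with $[\Phi,\Psi]=0$ satisfy $\Phi\approx_D\Psi$ [Sz, Theorem A].

**(Q7)** (A standard consequence of Connes's theorem.) An injective von Neumann algebra with separable predual and a faithful normal tracial state has a unital trace-preserving embedding in $\mathcal R^\omega$. This embedding is unique up to unitary conjugacy.

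## 3. Saturated ideals and balanced traces

In this section $F$ acts on a unital C\*-algebra $B$. The relation $\preceq$ is a preorder that contains $\le$ and is compatible with addition.

**Lemma 3.1.**

(a) *If $x'\ll x$ and $g\in F$, then $g\cdot x'\preceq x$.*

(b) *If $x'\ll x$ and $z+x\preceq y+x'$, then $z\preceq y$.*

(c) *If $z'\ll z\preceq y$, then $z'\preceq y'$ for some $y'\ll y$.*

*Proof.* For (a), use $gx'+g^{-1}(gx)=x+gx'$ and $gx'\ll gx$. Part (b) is immediate from (1). For (c), start from (1) and choose $x_j'\ll x_j''\ll x_j$. Then $z'+\sum g_jx_j''\ll y+\sum x_j'$. The left side is therefore at most $y'+\sum x_j'$ for some $y'\ll y$. ∎

**Lemma 3.2.** *Suppose $B$ embeds unitally in a stably finite algebra $C$ in which the action is implemented by unitaries. Then the action is incompressible.*

*Proof.* We use the scaling element argument of Blackadar and Cuntz. Suppose $[c]\preceq0$ with $c\ne0$. In $C\otimes\mathbb K$, relation (1) gives $a\oplus c\precsim(a-\varepsilon)_+$ for some positive $a$ and some $0<\varepsilon<\|c\|$.

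Let $f:[0,\infty)\to[0,1]$ be continuous, zero on $[0,\varepsilon/2]$ and one on $[\varepsilon,\infty)$. By Rørdam's lemma there is $y$ with $y^*y=f(a\oplus c)$ and with $yy^*$ in the hereditary subalgebra generated by $(a-\varepsilon)_+\oplus0$. Then $(1-y^*y)y=0$, so $v=y+(1-y^*y)^{1/2}$ is an isometry. But $v^*$ annihilates $0\oplus(c-\varepsilon)_+\neq0$. This contradicts stable finiteness. ∎

Call an ideal $\mathcal I$ of $B$ *saturated* if $z\preceq y\in\mathrm{Cu}(\mathcal I)$ implies $z\in\mathrm{Cu}(\mathcal I)$. Incompressibility says that $0$ is saturated.

Saturated ideals are invariant by Lemma 3.1(a), and intersections of saturated ideals are saturated. The closure $\mathcal I$ of an increasing union of saturated ideals $\mathcal I_\lambda$ is also saturated. This follows from Lemma 3.1(c), since $y'\ll y\in\mathrm{Cu}(\mathcal I)$ implies $y'\in\mathrm{Cu}(\mathcal I_\lambda)$ for some $\lambda$.

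**Proposition 3.3.** *Let $\mathcal I\subsetneq\mathcal J$ be saturated ideals with no saturated ideal strictly between them. There is a $\preceq$-monotone functional $d$ on $\mathrm{Cu}(\mathcal J)$ that vanishes exactly on $\mathrm{Cu}(\mathcal I)$ and is finite on*
$$W=\{x:\ x\ll y\text{ for some }y\in\mathrm{Cu}(\mathcal J)\}.$$

*Proof.* Write $z\preceq_{\mathcal I}y$ if $z\preceq y+k$ for some $k\in\mathrm{Cu}(\mathcal I)$. Let $u\in W\setminus\mathrm{Cu}(\mathcal I)$. The set
$$\{z:\ \text{for each }z'\ll z\text{ there is }n\text{ with }z'\preceq_{\mathcal I}nu\}$$
is an ideal of $\mathrm{Cu}(B)$, and it is saturated by Lemma 3.1(c). It contains $u$ and $\mathrm{Cu}(\mathcal I)$, and it lies in $\mathrm{Cu}(\mathcal J)$. Hence it equals $\mathrm{Cu}(\mathcal J)$. So every $u\in W\setminus\mathrm{Cu}(\mathcal I)$ is an order unit of the preordered monoid $(W,\preceq_{\mathcal I})$.

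Fix such a $u$. We claim that no $w\in W$ satisfies $u+w\preceq_{\mathcal I}w$. Otherwise, iteration gives $nu\preceq_{\mathcal I}w$ for all $n$. Choose $\tilde w\in W$ with $w\ll\tilde w$. For large $n$,
$$u+\tilde w\preceq_{\mathcal I}nu\preceq_{\mathcal I}w.$$
Lemma 3.1(b) gives $u\preceq_{\mathcal I}0$, contradicting saturation of $\mathcal I$.

Give the Grothendieck group of $W$ the cone $\{y-z:z\preceq_{\mathcal I}y\}$. Then $u$ is an order unit, and by the claim no negative multiple of $u$ lies in the cone. Following Goodearl and Handelman, apply the Hahn–Banach theorem to the sublinear function $x\mapsto\inf\{m/n:n\geq1,\ nx\le mu\}$. We obtain an additive, $\preceq_{\mathcal I}$-monotone map $d_0:W\to[0,\infty)$ with $d_0(u)=1$. It vanishes on $W\cap\mathrm{Cu}(\mathcal I)$. It is strictly positive on all other elements of $W$, since they are order units.

Put $d(x)=\sup\{d_0(x'):x'\ll x\}$. This is a functional on $\mathrm{Cu}(\mathcal J)$ with the required kernel, and $d\le d_0$ on $W$. It is $\preceq$-monotone by Lemma 3.1(c). ∎

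Let $I\subsetneq J$ be invariant ideals of a unital $F$-algebra $A$. A *balanced trace for $(I,J)$* is a densely finite lower semicontinuous trace $\tau$ on $J$ such that $I=\{a\in J:\tau(a^*a)=0\}$ and
$$d_\tau(z)\le d_\tau(y)\quad\text{whenever }y,z\in\mathrm{Cu}(J)\text{ and }z\preceq y\text{ in }\mathrm{Cu}(A).$$
A balanced trace is invariant, by Lemma 3.1(a).

## 4. Measuring finite-dimensional approximation

In this section and in §6, $A$ is separable, unital and nuclear, and $F$ has finitely many free generators, acting by $\alpha_1,\dots,\alpha_r$.

A *covariant pair* $(\pi,u)$ consists of a representation $\pi$ and unitaries $u_1,\dots,u_r$ with $\pi\alpha_i=\mathrm{Ad}(u_i)\pi$. Every representation $\gamma$ is a summand of $\bigoplus_{g\in F}\gamma\alpha_g^{-1}$, which is part of a covariant pair. This holds both on Hilbert spaces and in multiplier algebras of stable algebras.

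Fix a finite set $S=S^*$ of unitaries of $A$ containing $1$. Put $S'=SS\cup\bigcup_i\alpha_i(S)$. A *model* on a separable infinite-dimensional Hilbert space $H$ is a pair $X=(\phi,u)$, where $\phi:\operatorname{span}S'\to B(H)$ is \*-linear and $u$ is an $r$-tuple of unitaries. Its *error operators* are
$$\phi(ab)-\phi(a)\phi(b),\qquad u_i\phi(a)u_i^*-\phi(\alpha_ia)\qquad(a,b\in S).$$
Let $\operatorname{def}(X)$ be the largest of their norms. Considering the products $1\cdot1$ and $a^*a$ gives
$$\|\phi(a)\|\le1+\operatorname{def}(X)\qquad(a\in S).\tag{2}$$
Models of bounded defect are therefore uniformly bounded. We give models the topology of pointwise strong\* convergence, which is metrizable on bounded sets.

A model is *compact* if $\phi$ has compact values and every $u_i-1$ is compact. Define
$$m(X)=\inf\{\varepsilon:\ X\text{ is a limit of compact models of defect at most }\varepsilon\}.$$
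The function $m$ is unitarily invariant and lower semicontinuous, and $m(0,1)=0$. For bounded countable direct sums,
$$m\Big(\bigoplus X_k\Big)=\sup_k m(X_k).\tag{3}$$
For $\le$, approximate finitely many summands and use $(0,1)$ on the rest. For $\ge$, note that $X$ is a limit of unitary conjugates of $X\oplus Y$.

**Lemma 4.1.** *If a model $X$ is a compact perturbation of a covariant pair $Y$, then*
$$m(X)\le\max\{m(Y),\operatorname{def}(X)\}.$$

*Proof.* Write $Y=(\pi,v)$ and $X=(\pi+k,(y_iv_i)_i)$, where $k$ has compact values and the $y_i\in1+\mathbb K$ are unitary. Given $\varepsilon>m(Y)$, choose compact models $Y_n=(\pi_n,v_n)\to Y$ of defect at most $\varepsilon$. The models $X_n=(\pi_n+k,(y_iv_{n,i})_i)$ are compact and converge to $X$.

Let $\Delta$ be one of the error expressions. Each term of $\Delta(X_n)-\Delta(Y_n)$ contains a fixed compact factor, and its other factors converge boundedly in the strong\* topology. So this difference converges in norm to the compact operator $\Delta(X)-\Delta(Y)=\Delta(X)$.

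Also $\Delta(Y_n)\to0$ in the strong\* topology, so $\Delta(Y_n)$ is asymptotically orthogonal on both sides to every compact operator. Hence
$$\limsup\|\Delta(X_n)\|\le\max\{\varepsilon,\|\Delta(X)\|\}.\qquad∎$$

**Lemma 4.2.** *Let $D$ be $\sigma$-unital, $z\in M(D)$ unitary and $T\subset M(D)$ finite. There are unitaries $\zeta_n\in1+M_2(D)$ converging strictly to $z\oplus z^*$ such that*
$$\limsup\|[\zeta_n,x\oplus x]\|\le2\|[z,x]\|\qquad(x\in T).$$

*Proof.* Let $(e_n)$ be an approximate unit of $D$ that is quasicentral for $T$. Let $R_n$ be the $2\times2$ rotation matrix with angle $\pi e_n/2$. Take $\zeta_n=(z\oplus1)R_n(z^*\oplus1)R_n^*$. ∎

**Lemma 4.3.** *Let $(\pi,u)$ and $(\rho,v)$ be covariant pairs on $H$ with $\|\pi(a)-\rho(a)\|\le\delta\le1$ for $a\in S'$. Then $m(\pi,u)\le\max\{m(\rho,v),6\delta\}$.*

*Proof.* The unitary $z_i=u_iv_i^*$ commutes with $\rho(\alpha_i(S))$ up to $2\delta$. Apply Lemma 4.2 to get unitaries $\zeta_{i,n}$. Choose finite rank projections $e_n\uparrow1$ and put
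$$X_n=\Big(\big(\rho+e_n(\pi-\rho)e_n\big)\oplus\rho,\ \big(\zeta_{i,n}(v_i\oplus v_i)\big)_i\Big).$$
This is a compact perturbation of $(\rho,v)\oplus(\rho,v)$. Its multiplicative errors are at most $4\delta$, and its covariance errors are at most $6\delta+o(1)$. Moreover $X_n\to(\pi,u)\oplus(\rho,(z_i^*v_i)_i)$. Now use Lemma 4.1, lower semicontinuity and (3). ∎

Suppose $(\pi,u)$ and $(\rho,v)$ are covariant pairs with $\ker\rho\subset\ker\pi$. By (Q5), $\rho^{(\infty)}\oplus0\oplus\pi$ is approximately unitarily equivalent to $\rho^{(\infty)}\oplus0$. Lemma 4.3 and (3) give $m(\pi,u)\le m(\rho,v)$. For an invariant ideal $I$ we may therefore define
$$\mu(I)=m(\pi,u),\quad\text{where }(\pi,u)\text{ is any covariant pair with }\ker\pi=I.$$
The function $\mu$ is decreasing, and $\mu(A)=0$. Since $A$ is separable, any intersection of ideals is the intersection of a countable subfamily. Thus (3) gives
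$$\mu\Big(\bigcap I_\lambda\Big)=\sup_\lambda\mu(I_\lambda).\tag{4}$$

**Lemma 4.4.** *Let $I$ be the closure of an increasing union of invariant ideals $I_\lambda$, and let $\varepsilon>0$. Then $\mu(I_\lambda)\le\max\{\mu(I),\varepsilon\}$ for some $\lambda$.*

*Proof.* If $I=A$, then some $I_\lambda$ equals $A$. Otherwise let $\psi:A/I\to A$ be a unital completely positive lift, given by the Choi–Effros theorem. For small $\eta>0$, choose $\lambda$ such that $\psi(a+I)-a$ is within $\eta$ of $I_\lambda$ for all $a\in S'$. Let $(\pi,u)$ be a unital covariant pair on $H$ with kernel $I_\lambda$.

Dilate $\pi\psi$ by Stinespring's theorem, and enlarge the dilation to a unital covariant pair $(\rho,v)$ vanishing on $I$. For $a\in S'$, the compression of the unitary $\rho(a)$ to $H$ is within $\eta$ of the unitary $\pi(a)$. The off-diagonal corners of $\rho(a)$ thus have norm at most $\sqrt{2\eta}$. Writing $\rho_1$ for the compression of $\rho$ to $H^\perp$, we get
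$$\|\rho(a)-\pi(a)\oplus\rho_1(a)\|\le\eta':=\eta+\sqrt{2\eta}\qquad(a\in S').$$
The maps $(\pi\oplus\rho_1)^{(\infty)}$ and $\pi\oplus(\pi\oplus\rho_1)^{(\infty)}$ are unitarily equivalent. Hence $\pi\oplus\rho^{(\infty)}$ is within $2\eta'$ on $S'$ of a unitary conjugate of $\rho^{(\infty)}$. Lemma 4.3 and (3) give $\mu(I_\lambda)\le\max\{\mu(I),12\eta'\}$. ∎

## 5. An equivariant lifting lemma

**Lemma 5.1.** *Let $L$ be a nonzero proper ideal of a unital C\*-algebra $E$ such that:*

(i) *$L$ has real rank zero, $K_1(L)=0$, and $K_0(L)$ is divisible;*

(ii) *$K_0(L)\to K_0(E)$ is injective;*

(iii) *for every $x\in E_+\setminus L$ and every projection $p\in L$, there is $y\in L$ with $y^*xy=p$.*

*Let $C$ be a separable nuclear UCT algebra with automorphisms $\alpha_1,\dots,\alpha_r$. Let $\Theta:C\to E/L$ be a \*-homomorphism with $\Theta^+$ injective, and let $w_i\in E$ be unitaries with $\Theta\alpha_i=\mathrm{Ad}(w_i+L)\Theta$. Then $\Theta$ lifts to a \*-homomorphism $\Phi:C\to E$ such that each $\Phi\alpha_i$ is a point-norm limit of maps $\mathrm{Ad}(yw_i)\Phi$, with $y$ a unitary in $1+L$.*

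*Proof.* We first reduce to separable $E$. Start with a separable unital subalgebra $E_1$ containing the $w_i$, a nonzero element of $L$, and lifts of a dense sequence in $\Theta(C)$. Given $E_n$, put $L_n=E_n\cap L$. Form $E_{n+1}$ by adjoining countably many elements of $L$ that do the following:

* approximate a dense set of self-adjoint elements of $L_n$ by self-adjoint elements of finite spectrum;
* kill $K_1(L_n)$ and the kernel of $K_0(L_n)\to K_0(E_n)$, and divide each element of $K_0(L_n)$ by each positive integer;
* witness (iii) for all pairs $((x-\varepsilon)_+,p)$ with $(x-\varepsilon)_+\notin L$, where $\varepsilon>0$ is rational and $x,p$ range over countable dense sets of positive elements of $E_n$ and projections of $L_n$.

The closed unions satisfy (i) and (ii), by continuity of $K$-theory. They satisfy (iii) because close projections are equivalent, and because $\|x-x'\|<\varepsilon$ implies $(x'-\varepsilon)_+=d^*xd$ for some $d$. So assume $E$ is separable.

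By (iii), $L$ is essential, so $E\subset M(L)$. Taking $x=1-p$ in (iii) shows that every projection $p\in L$ is equivalent to one orthogonal to it. Hence $L$ is stable [HR].

Let $x\in E_+\setminus L$. By (iii), every projection of $L$ is equivalent to one in $\overline{xLx}$. Replacing $x$ by $(1-q)x(1-q)$, we can make the new projection orthogonal to any given projection $q\in\overline{xLx}$. Inductively, choose mutually orthogonal projections in $\overline{xLx}$ consisting of infinitely many copies of each member of a countable approximate unit of projections of $L$. They generate a stable hereditary subalgebra that is full in $L$. Thus (Q6) applies to $\Theta$.

By (ii), the index map of $\Theta$ vanishes. By (Q3) and (Q6), $\Theta$ has a lift $\Phi_0:C\to M(L)$. Every lift takes values in $E$. Since $K_0(L)$ is a divisible subgroup of $K_0(E)$, there is a retraction $R:K_0(E)\to K_0(L)$. By (Q3) and (Q6), choose a lift $\Phi$ such that $[\Phi,\Phi_0]$ induces $-R\circ K_0(\Phi_0)$. Then $R\circ K_0(\Phi)=0$.

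The Cuntz pair $(\Phi\alpha_i,\mathrm{Ad}(w_i)\Phi)$ induces on $K_0$ the map
$$R\circ\big(K_0(\Phi)K_0(\alpha_i)-K_0(\Phi)\big)=0.$$
Its $KK$-class vanishes by (Q3). Apply the last part of (Q6) to $\Theta\alpha_i$. ∎

## 6. Crossing a gap

**Proposition 6.1.** *Let $I\subsetneq J$ be invariant ideals of $A$ such that $A/I$ and $A/J$ satisfy the UCT. If $(I,J)$ has a balanced trace $\tau$, then $\mu(I)\le\mu(J)$.*

The proof occupies this section. The case $J=A$ is allowed.

Let $\mathcal M=\mathcal R^\omega\bar\otimes B(\ell^2)$, with its trace $\mathrm{Tr}$, and let $D=\mathcal R^\omega\otimes\mathbb K$. Then $D$ is a hereditary subalgebra of $\mathcal M$, and $M(D)\subset\mathcal M$. We have $K_1(D)=0$, and $\mathrm{Tr}$ identifies $K_0(D)$ with $\mathbb R$. We write $\chi_U(x)$ for spectral projections.

Projections $P\equiv Q$ in $M_n(M(D))$ have a difference class $[P:Q]\in K_0(D)$. It satisfies $[P:Q]+[Q:R]=[P:R]$, and it vanishes if $P$ and $Q$ are conjugate by a unitary in $1+M_n(D)$. It is given by the Breuer index formula
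$$[P:Q]=\mathrm{Tr}(P\wedge Q^\perp)-\mathrm{Tr}(P^\perp\wedge Q).\tag{5}$$
Indeed, the two meets lie in $M_n(D)$. Once they are removed from $P$ and $Q$, the polar part of $QP+Q^\perp P^\perp$ is a unitary in $1+M_n(D)$ conjugating $P$ to $Q$.

For positive $x\in M_n(A)$, let $\langle x>s\rangle$, $\langle x<t\rangle$ and $\langle s<x<t\rangle$ denote the Cuntz classes of $f(x)$, where $f\geq0$ is continuous and nonzero exactly on the indicated set.

### Step 1. A covariant pair realizing the trace

*There is a covariant pair $(\theta,w)$ of $A$ in $M(D)$ such that*
$$\theta(J)\subset D,\qquad \mathrm{Tr}\circ\theta=\tau\ \text{ on }J_+.\tag{6}$$

The algebra $M=\pi_\tau(J)''$ is injective and has separable predual, and $\tau$ extends to a faithful normal semifinite trace on it. The representation $\pi_\tau$ extends to $\theta:A\to M$. The $\alpha_i$ extend to trace-preserving automorphisms of $M$, for which $\theta$ is equivariant.

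Choose projections $e_k\in M$ of finite trace whose central supports are orthogonal and sum to $1_M$. Choose partial isometries $x_{kj}$ with $x_{kj}^*x_{kj}\le e_k$ and $\sum x_{kj}x_{kj}^*=1_M$. The map $x\mapsto\bigoplus_k(x_{kl}^*xx_{kj})_{l,j}$ is a trace-preserving embedding of $M$ in $\bigoplus_ke_kMe_k\bar\otimes B(\ell^2)$. Nonzero finite corners of $\mathcal M$ are isomorphic to $\mathcal R^\omega$. By (Q7), we may therefore assume that $M\subset\mathcal M$, possibly nonunitally, with $\mathrm{Tr}|_M=\tau$.

For each $i$, (Q7) also gives partial isometries $y_k\in\mathcal M$ from $e_k$ to $\alpha_i(e_k)$ implementing $\alpha_i$ on $e_kMe_k$. Then
$$w_i=1-1_M+\sum_{k,j}\alpha_i(x_{kj})y_kx_{kj}^*$$
is a unitary implementing $\alpha_i$ on $M$.

Let $h\in J$ be strictly positive. Choose $h'\in\mathcal M_+$ with support $1-1_M$ and with $\mathrm{Tr}\,\chi_{(t,\infty)}(h')<\infty$ for $t>0$. Put $b=\theta(h)+h'$. The projections $\chi_{(1/n,\infty)}(b)$ have finite trace and increase to $1$. Interlacing them with increasing projections of traces $1,2,3,\dots$ shows that $\overline{b\mathcal Mb}$ is unitarily conjugate to $D$. So assume it equals $D$.

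Then $\theta(J)\subset D$. The elements $\theta(a)b$, $w_ib$ and $w_i^*b$ lie in $\overline{b\mathcal M}$, so $\theta(a)$ and $w_i$ are multipliers of $D$. This proves the assertion.

Property (6) implies that $J\cap\ker\theta=I$, and that $d_\tau([c])$ is the trace of the support of $\theta(c)$ for $c\in M_n(J)_+$. It is preserved when we add a covariant pair vanishing on $J$.

### Step 2. The index vanishes

Let $x\in M_n(A)$ be a contraction lifting a unitary of $M_n(A/J)$. For $0<s<s'<t<1$,
$$\langle xx^*<s\rangle+\langle xx^*>s\rangle\le n[1]\le\langle x^*x<t\rangle+\langle x^*x>s'\rangle.$$
Since $\langle x^*x>s'\rangle=\langle xx^*>s'\rangle\ll\langle xx^*>s\rangle$, we get $\langle xx^*<s\rangle\preceq\langle x^*x<t\rangle$. Both classes lie in $\mathrm{Cu}(J)$. Put $X=\theta(x)+1-\theta(1)$. As $\tau$ is balanced and densely finite,
$$\mathrm{Tr}(\ker X^*)\le\mathrm{Tr}\,\chi_{[0,t)}(X^*X)<\infty.$$
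Letting $t\to0$, and then exchanging $x$ and $x^*$, gives $\mathrm{Tr}(\ker X)=\mathrm{Tr}(\ker X^*)$.

So the extension $A/J\to M(D)/D$ induced by $\theta$ has zero index map. By (Q3), it splits after adding a representation of $A/J$, which we may enlarge to a covariant pair. Add this pair to $(\theta,w)$. We now have a \*-homomorphism
$$\rho:A\to M(D),\qquad \rho(J)=0,\qquad\rho\equiv\theta.$$

### Step 3. The obstruction to covariance of $\rho$

Define
$$f_i=[\rho\alpha_i,\mathrm{Ad}(w_i)\rho]\in KK(A/J,D)=\mathrm{Hom}(K_0(A/J),\mathbb R).$$

**Claim.** *If $x_i\in K_0(A/J)$ and $\sum_i(\alpha_ix_i-x_i)=0$, then $\sum_if_i(x_i)=0$.*

For a positive contraction $a\in M_n(A)$ lifting a projection of $M_n(A/J)$, and $0<t<1$, set
$$h_t(a)=[\chi_{(t,\infty)}(\theta(a)):\rho(a)].$$
This is defined because $a-a^2\in M_n(J)$ and $D$ is hereditary in $\mathcal M$. We need three properties.

* The function $h_t$ is additive on direct sums. It is invariant under conjugation by unitaries of $M_n(A)$, since $\theta\equiv\rho$.
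* For $s<t$, we have $h_s(a)-h_t(a)=\mathrm{Tr}\,\chi_{(s,t]}(\theta(a))<\infty$. So $t\mapsto h_t(a)$ is continuous outside a countable set.
* If $a,a'$ lift the same projection, $\|a-a'\|\le\delta$ and $t+\delta<1$, then
$$h_{t+\delta}(a')\le h_t(a).\tag{7}$$
This follows from (5), because $\chi_{(t+\delta,\infty)}(\theta(a'))\wedge\chi_{[0,t]}(\theta(a))=0$.

If $a$ lifts $p$, covariance of $\theta$ gives
$$f_i([p])=h_t(a)-h_t(\alpha_ia).$$
In particular $f_i([1])=0$. So in the Claim we may assume $x_i=[p_i]$ for projections $p_i$. Choose positive contractive lifts $a_i$ of the $p_i$.

After adding $1_k\oplus0_l$ for suitable $k,l$, the projections $\bigoplus p_i$ and $\bigoplus\alpha_ip_i$ are conjugate by a unitary in the identity component. This unitary lifts to a unitary $U\in M_n(A)$. Thus
$$a=\bigoplus_ia_i\oplus1_k\oplus0_l,\qquad b=U\Big(\bigoplus_i\alpha_ia_i\oplus1_k\oplus0_l\Big)U^*$$
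lift the same projection $p$, and $\sum f_i(x_i)=h_t(a)-h_t(b)$ for all $t$. Fix a continuity point $t$ of both functions, and let $\delta>0$ be small.

*We perturb $a$ and $b$ so that they act as units on a common lift of $p$.* Let $c_0=a^{1/2}(1-e)a^{1/2}$, with $e$ far out in an approximate unit of $M_n(J)$. Both $(1-a)a^{1/2}$ and $(1-b)a^{1/2}$ lie in $M_n(J)$, so $(1-a)c_0$ and $(1-b)c_0$ are as small as we wish. Put $c_1=\min(2c_0,1)$, $c=(2c_0-1)_+$, and
$$a'=1-(1-c_1)(1-a)(1-c_1),\qquad b'=1-(1-c_1)(1-b)(1-c_1).$$
Then $a',b',c$ are positive contractions lifting $p$, and $a'c=c=b'c$. For suitable $e$, both $\|a-a'\|$ and $\|b-b'\|$ are less than $\delta/2$.

Take $1<s<s'<2$ with $s-1$ not an eigenvalue of $\theta(c)$. Since $a'+c$ and $b'+c$ lift $2p$, the classes
$$y=\langle t-\delta<a'+c<s'\rangle,\qquad z=\langle t+\delta<b'+c<s\rangle$$
lie in $\mathrm{Cu}(J)$. The norm estimates, and functional calculus in the commutative algebras $C^*(a',c)$ and $C^*(b',c)$, give
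$$\begin{aligned}
z+\langle a>t-\tfrac\delta2\rangle&\le z+\langle a'>t-\delta\rangle\le z+y+\langle c>s-1\rangle\\
&\le y+\langle b'>t+\delta\rangle\le y+\langle b>t+\tfrac\delta2\rangle.
\end{aligned}$$
Here
$$\langle a>t-\tfrac\delta2\rangle=\sum_i\langle a_i>t-\tfrac\delta2\rangle+k[1],\qquad
\langle b>t+\tfrac\delta2\rangle=\sum_i\alpha_i\langle a_i>t+\tfrac\delta2\rangle+k[1].$$
Since $\langle a_i>t+\frac\delta2\rangle\ll\langle a_i>t-\frac\delta2\rangle$ and $[1]\ll[1]$, this is an instance of (1), using the inverses of the generators. So $z\preceq y$, and hence $d_\tau(z)\le d_\tau(y)$. Letting $s'\downarrow s$ gives
$$\mathrm{Tr}\,\chi_{(t+\delta,s)}(\theta(b'+c))\le\mathrm{Tr}\,\chi_{(t-\delta,s)}(\theta(a'+c)).$$
Adding $\chi_{(s-1,\infty)}(\theta(c))$ to these two projections yields $\chi_{(t+\delta,\infty)}(\theta(b'))$ and $\chi_{(t-\delta,\infty)}(\theta(a'))$, respectively. Therefore $h_{t+\delta}(b')\le h_{t-\delta}(a')$.

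By (7), $h_{t+2\delta}(b)\le h_{t-2\delta}(a)$. Letting $\delta\to0$ gives $h_t(b)\le h_t(a)$. The same argument with $a$ and $b$ exchanged gives equality. This proves the Claim.

### Step 4. Comparison with a scalar covariant pair

By the Claim and divisibility of $\mathbb R$, there is a homomorphism $g:K_0(A/J)\to\mathbb R$ with $f_i=g\alpha_i-g$ for all $i$. Represent $g$ by a Cuntz pair $(\gamma,\gamma')$ on $A/J$. Adding the same representation to both members, we may assume that $\gamma$ belongs to a covariant pair $(\gamma,w')$. Then
$$[\gamma'\alpha_i,\mathrm{Ad}(w_i')\gamma']=[\gamma'\alpha_i,\gamma\alpha_i]+[\mathrm{Ad}(w_i')\gamma,\mathrm{Ad}(w_i')\gamma']=-g\alpha_i+g.$$
Replacing $(\theta,w,\rho)$ by $(\theta\oplus\gamma,w\oplus w',\rho\oplus\gamma')$ therefore makes every $f_i$ zero.

Now (Q4) supplies a stabilizing representation of $A/J$ for each $i$. Enlarge their direct sum to a covariant pair, and add it to both $(\theta,w)$ and $\rho$. We then have
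$$\mathrm{Ad}(w_i)\rho\approx_D\rho\alpha_i\qquad(1\le i\le r).\tag{8}$$

Fix a covariant pair $(\sigma,v)$ on $\ell^2$ of infinite multiplicity, with $\ker\sigma=J$ and $\sigma(1)\ne1$. Regard it as a pair in $M(D)$, and add it to both $(\theta,w)$ and $\rho$. Now $\ker\theta=I$, and (8) still holds. We prove the following.

**(∗)** *For every finite $\Omega\subset A$ and $\eta>0$, there are a \*-homomorphism $\Theta:A\to M(D)$ with kernel $I$ and unitaries $u_i\in M(D)$ such that $\Theta\equiv\sigma$, $u_i\equiv v_i$, and*
$$\|u_i\Theta(a)u_i^*-\Theta(\alpha_ia)\|<10\eta\qquad(a\in\Omega).$$

By (Q5), after conjugating $(\theta,w,\rho)$ by a unitary, we may assume that $\theta\equiv\rho\equiv\sigma$ and that $\rho$ is within $\eta$ of $\sigma$ on $\Omega\cup\bigcup_i\alpha_i(\Omega)$. By (8), there are unitaries $y_i\in1+D$ with
$$\|\mathrm{Ad}(y_iw_i)\sigma(a)-\sigma(\alpha_ia)\|<3\eta\qquad(a\in\Omega).\tag{9}$$
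Thus $z_i=y_iw_iv_i^*$ commutes with $\sigma(\alpha_i(\Omega))$ up to $3\eta$. Apply Lemma 4.2 to get $\zeta_{i,n}$. Since $\theta(a)-\sigma(a)\in D$, for $a\in\Omega$ and large $n$ the element
$$\mathrm{Ad}\big(\zeta_{i,n}(v_i\oplus v_i)\big)\big(\theta(a)\oplus\sigma(a)\big)$$
is within $7\eta$ of
$$\big(\sigma(\alpha_ia)+\mathrm{Ad}(y_iw_i)(\theta(a)-\sigma(a))\big)\oplus\sigma(\alpha_ia).$$
By (9), this is within $3\eta$ of $\mathrm{Ad}(y_i)\theta(\alpha_ia)\oplus\sigma(\alpha_ia)$. Take
$$\Theta=\theta\oplus\sigma,\qquad u_i=(y_i^*\oplus1)\zeta_{i,n}(v_i\oplus v_i),$$
and identify $(\sigma,v)\oplus(\sigma,v)$ with $(\sigma,v)$. This proves (∗).

### Step 5. Lifting to norm approximations

Let $P=C^*(1,\sigma(A),v_1,\dots,v_r)\subset B(\ell^2)$, so that $P\cap\mathbb K=0$. Put $\widehat D=\mathcal Q_\omega\otimes\mathbb K$. The canonical surjection $\mathcal Q_\omega\to\mathcal R^\omega$ induces a surjection $\widehat D\to D$. Taking norm ultrapowers, set
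$$E=\widehat D_\omega+P\subset M(\widehat D)_\omega,\qquad L=\ker(\widehat D_\omega\to D_\omega).$$
Then $E$ is a split extension of $P$ by $\widehat D_\omega$, and $E/L=D_\omega+P\subset M(D)_\omega$.

We check the hypotheses of Lemma 5.1. The algebra $\widehat D_\omega$ has real rank zero. Projections in its matrix algebras satisfy cancellation, and any two are comparable. Each nonzero corner by a projection is isomorphic to $(\mathcal Q_\omega)_\omega$, which has trivial $K_1$ and contains $\mathcal Q$ unitally. These facts follow from the corresponding facts for $\mathcal Q\otimes\mathbb K$ by choosing representing sequences.

The ideal $L$ therefore has real rank zero, and so has an approximate unit of projections. Condition (i) follows from the description of the corners. Cancellation shows that $K_0(L)\to K_0(\widehat D_\omega)$ is injective, and the splitting then gives (ii).

For (iii), let $x\in E_+\setminus L$. The ideal $D_\omega$ is essential in $M(D)_\omega$, so $d^*xd\notin L$ for some $d\in\widehat D_\omega$. By real rank zero, there is a projection $q\in\widehat D_\omega\setminus L$ with $q\precsim x$. A projection $p\in L$ cannot dominate $q$, so $p\precsim q\precsim x$. This gives (iii).

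Apply (∗) to increasing finite sets with dense union, with $\eta\to0$. This yields an embedding $\Theta:A/I\to E/L$ that is exactly covariant for unitaries in $(1+D_\omega)v_i$. Its unital extension $\Theta^+$ is injective, because $\Theta$ agrees with the degenerate representation $\sigma$ modulo $D_\omega$. The unitary group of $1+D$ is connected, so these unitaries lift coordinatewise to unitaries in $(1+\widehat D_\omega)v_i$.

Lemma 5.1 gives an embedding $\Phi:A/I\to E$ such that $\Phi-\sigma$ takes values in $\widehat D_\omega$. On any finite set, $\Phi$ is covariant up to arbitrarily small error for suitable unitaries $u_i\in(1+\widehat D_\omega)v_i$.

We return to Hilbert space using
$$E\subset(\widehat D+P)_\omega,\qquad \widehat D+P\subset(\mathcal Q\otimes\mathbb K+P)_\omega,\qquad \mathcal Q\otimes\mathbb K=\overline{\bigcup_lM_{l!}\otimes\mathbb K}.$$
At each of the first two stages, choose a \*-linear lift of $\Phi-\sigma$ and unitary lifts of the $u_iv_i^*$, and pass to a suitable coordinate. At the third stage, approximate on the relevant finite-dimensional subspace.

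Thus, for any finite $\Omega\subset A$ and $\eta>0$, we obtain a \*-linear map $\phi:A\to B(\mathbb C^{l!}\otimes\ell^2)$ and unitaries $u_i$ such that:

* $(\phi,u)$ is a compact perturbation of $(1\otimes\sigma,1\otimes v)$;
* its multiplicative and covariance errors on $\Omega$ are less than $\eta$;
* $\big|\|\phi(a)\|-\|a+I\|\big|<\eta$ for $a\in\Omega$.

### Step 6. Conclusion

Let $\Omega_n$ increase to a countable dense invariant $\mathbb Q[i]$-\*-subalgebra of $A$ containing $S'$, and let $\eta_n\to0$. Regard the resulting pairs $X_n$ as acting on one Hilbert space $H$. By Lemma 4.1,
$$\limsup m(X_n)\le\mu(J).$$
On the Hilbert space ultrapower of $H$, the $X_n$ define a covariant pair of $A$ with kernel $I$. Let $Y$ be its restriction to a separable infinite-dimensional reducing subspace $H_0$ on which the kernel is still $I$.

Lift an orthonormal basis of $H_0$ to sequences and apply Gram–Schmidt. This gives unitaries $W_n:H_0\to H$ such that $(W_n\xi)_n$ represents $\xi$ for every $\xi\in H_0$. Then $W_n^*X_nW_n\to Y$ along $\omega$. Lower semicontinuity gives $\mu(I)=m(Y)\le\mu(J)$, proving Proposition 6.1. ∎

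## 7. Proofs of the main results

**Theorem 7.1.** *Let a countable free group $F$ act incompressibly on a unital C\*-algebra $B$. Let $A\subset B$ be an invariant, separable, nuclear, unital subalgebra. Suppose $A/(A\cap\mathcal I)$ satisfies the UCT for every invariant ideal $\mathcal I$ of $B$. Then $A\rtimes_rF$ is MF.*

*Proof.* Choose a maximal chain $\mathscr C$ of saturated ideals of $B$. It contains $0$ and $B$. By maximality, it is closed under intersections and closures of unions.

Fix finitely many free generators, a set $S$ as in §4, and $\varepsilon>0$. Let $\mathcal J$ be the intersection of all $\mathcal I\in\mathscr C$ with $\mu(A\cap\mathcal I)\le\varepsilon$; the ideal $B$ is one of these. By (4), $J=A\cap\mathcal J$ satisfies $\mu(J)\le\varepsilon$.

Suppose $\mathcal J\ne0$. Let $\mathcal I$ be the closure of the union of the members of $\mathscr C$ strictly below $\mathcal J$. There are two cases.

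*Case $\mathcal I=\mathcal J$.* Intersection with $A$ commutes with closures of increasing unions of ideals. By Lemma 4.4, some $\mathcal I'\in\mathscr C$ strictly below $\mathcal J$ has $\mu(A\cap\mathcal I')\le\varepsilon$. This contradicts the definition of $\mathcal J$.

*Case $\mathcal I\ne\mathcal J$.* By maximality of $\mathscr C$, no saturated ideal lies strictly between them. Put $I=A\cap\mathcal I$. If $I\ne J$, pull the functional of Proposition 3.3 back to $\mathrm{Cu}(J)$. By (Q2), it comes from a balanced trace for $(I,J)$. This trace is also balanced for the subgroup generated by our chosen generators, so Proposition 6.1 gives $\mu(I)\le\mu(J)\le\varepsilon$. If $I=J$, this bound is immediate. Again we contradict the definition of $\mathcal J$.

Hence $\mathcal J=0$. As $\varepsilon$ was arbitrary, $\mu(0)=0$ for every $S$.

It remains to verify (Q1). Given $\Omega$ and $\varepsilon$, use the Russo–Dye theorem to write each $a\in\Omega$ as a finite combination $\sum\lambda_ja_j$ of unitaries with $\sum|\lambda_j|<\|a\|+\varepsilon$. Choose $S$ containing all these unitaries.

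Since $\mu(0)=0$, a faithful covariant pair is a limit of compact models with defects tending to zero. Eventually these models satisfy the three estimates in (Q1). The upper norm bound follows from (2), and the lower bound from strong lower semicontinuity of the norm. After a small perturbation, the values of $\phi$ and the operators $u_i-1$ are supported on one finite-dimensional subspace. Restrict to that subspace and extend $\phi$ \*-linearly to $A$. ∎

**Reduction to unital algebras.** If $A$ is nonunital, then $A^+\rtimes_rG$ is a split extension of $C_r^*(G)$ by $A\rtimes_rG$. A split extension of stably finite algebras is stably finite: an isometry has unitary image in the quotient, and multiplying by the inverse of the lifted unitary moves it into the unitization of the ideal.

The UCT hypotheses also pass to $A^+$. Indeed, every quotient of $A^+$ is a quotient of $A$ or the unitization of one, the UCT is preserved by nuclear extensions, and $C^*(N)$ satisfies the UCT for amenable $N$ [HK, MN]. So we may assume $A$ is unital in both theorems.

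**Proof of Theorem A.** The implication (1)⇒(2) is standard. Lemma 3.2 gives (2)⇒(3). Theorem 7.1 with $B=A$ gives (3)⇒(1). ∎

**Proof of Theorem B.** Suppose $A\rtimes_rG$ is stably finite. If $G_0\le G$ has finite index $k$, then
$$A\rtimes_rG_0\subset A\rtimes_rG\hookrightarrow M_k(A\rtimes_rG_0).$$
We may thus assume that $G/N=F$ is free, so that $G=N\rtimes F$. Put $C=A\rtimes_rG$, which is exact.

Let $T=\big(\bigotimes_NM_{2^\infty}\big)\rtimes N$ be the Bernoulli crossed product. It is simple, nuclear, monotracial and satisfies the UCT [ORS, Proposition 2.1]. The algebra $T\rtimes_rF$ contains $C_r^*(G)$ and is MF [RS, Corollary 1.3]. Since $C$ is exact, [RS, Proposition 3.5] gives
$$B:=C\otimes(T\rtimes_rF)\subset C\otimes\mathcal Q_\omega\subset(C\otimes\mathcal Q)_\omega.$$
So $B$ is stably finite.

By Fell absorption, $\delta(au_g)=au_g\otimes\lambda_g$ embeds $C$ in $B$. Let $s\in F$ act on $B$ by $\mathrm{Ad}\,\delta(u_s)$. This action is incompressible by Lemma 3.2, and it preserves the nuclear subalgebra $A_1=\delta(A\rtimes N)\subset C\otimes T$.

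Let $\mathcal I$ be an ideal of $B$. As $T$ is simple and nuclear, $\mathcal I\cap(C\otimes T)=\mathcal I_0\otimes T$ for an ideal $\mathcal I_0$ of $C$. Thus $A_1/(A_1\cap\mathcal I)$ is the image of $A\rtimes N$ in $(C/\mathcal I_0)\otimes C_r^*(N)$. By Fell absorption, this image is $(A/(A\cap\mathcal I_0))\rtimes N$, which satisfies the UCT. Theorem 7.1 shows that $A_1\rtimes_rF\cong A\rtimes_rG$ is MF.

For the last assertion we use the following consequence of [HK] and [MN, §9]. If a countable amenable group $N$ acts on a separable algebra $A_0$, and $A_0\rtimes H$ satisfies the UCT for every finite subgroup $H\le N$, then so does $A_0\rtimes N$. Type I algebras satisfy the UCT and are closed under quotients and finite group crossed products. Locally type I algebras satisfy the UCT [Da] and are closed under quotients. This covers both cases. ∎

**Proof of Corollary C.** The algebras listed are nuclear, and nuclear MF algebras are quasidiagonal [BK]. Apply Theorem A with $F$ trivial, and Theorem B with $G=N$. ∎

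## References

[BK] B. Blackadar, E. Kirchberg, *Generalized inductive limits of finite-dimensional C\*-algebras*, Math. Ann. 307 (1997).

[BlK] E. Blanchard, E. Kirchberg, *Non-simple purely infinite C\*-algebras: the Hausdorff case*, J. Funct. Anal. 207 (2004).

[Br] N. Brown, *AF embeddability of crossed products of AF algebras by the integers*, J. Funct. Anal. 160 (1998).

[BD] N. Brown, M. Dadarlat, *Extensions of quasidiagonal C\*-algebras and K-theory*, Adv. Stud. Pure Math. 38 (2004).

[CGSTW] J. Carrión, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, *Classifying \*-homomorphisms I*, arXiv:2307.06480.

[CEI] K. Coward, G. Elliott, C. Ivanescu, *The Cuntz semigroup as an invariant for C\*-algebras*, J. Reine Angew. Math. 623 (2008).

[Da] M. Dadarlat, *Some remarks on the universal coefficient theorem in KK-theory*, Math. Scand. 93 (2003).

[DE] M. Dadarlat, S. Eilers, *Asymptotic unitary equivalence in KK-theory*, K-Theory 23 (2001).

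[EK] G. Elliott, D. Kucerovsky, *An abstract Voiculescu–Brown–Douglas–Fillmore absorption theorem*, Pacific J. Math. 198 (2001).

[ERS] G. Elliott, L. Robert, L. Santiago, *The cone of lower semicontinuous traces on a C\*-algebra*, Amer. J. Math. 133 (2011).

[Ga] J. Gabe, *Traceless AF embeddings and unsuspended E-theory*, Geom. Funct. Anal. 30 (2020).

[Ha] U. Haagerup, *Quasitraces on exact C\*-algebras are traces*, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).

[HT] U. Haagerup, S. Thorbjørnsen, *A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group*, Ann. of Math. 162 (2005).

[HK] N. Higson, G. Kasparov, *E-theory and KK-theory for groups which act properly and isometrically on Hilbert space*, Invent. Math. 144 (2001).

[HR] J. Hjelmborg, M. Rørdam, *On stability of C\*-algebras*, J. Funct. Anal. 155 (1998).

[Ka] G. Kasparov, *Hilbert C\*-modules: theorems of Stinespring and Voiculescu*, J. Operator Theory 4 (1980).

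[KN] D. Kerr, P. Nowak, *Residually finite actions and crossed products*, Ergodic Theory Dynam. Systems 32 (2012).

[MN] R. Meyer, R. Nest, *The Baum–Connes conjecture via localisation of categories*, Topology 45 (2006).

[ORS] N. Ozawa, M. Rørdam, Y. Sato, *Elementary amenable groups are quasidiagonal*, Geom. Funct. Anal. 25 (2015).

[Pi] M. Pimsner, *Embedding some transformation group C\*-algebras into AF-algebras*, Ergodic Theory Dynam. Systems 3 (1983).

[Ra] T. Rainone, *MF actions and K-theoretic dynamics*, J. Funct. Anal. 267 (2014).

[RS] T. Rainone, C. Schafhauser, *Crossed products of nuclear C\*-algebras by free groups and their traces*, arXiv:1601.06090; Adv. Math. 347 (2019). Numbering follows the 2016 preprint.

[RoS] J. Rosenberg, C. Schochet, *The Künneth theorem and the universal coefficient theorem for Kasparov's generalized K-functor*, Duke Math. J. 55 (1987).

[S1] C. Schafhauser, *Subalgebras of simple AF-algebras*, Ann. of Math. 192 (2020).

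[S2] C. Schafhauser, *On the AF embedding problem*, arXiv:2611.27471.

[Sh] T. Shulman, *Homotopy lifting, asymptotic homomorphisms, and traces*, arXiv:2508.00125.

[Sp] J. Spielberg, *Embedding C\*-algebra extensions into AF algebras*, J. Funct. Anal. 81 (1988).

[Sz] G. Szabó, *The uniqueness theorem for Kasparov theory*, arXiv:2601.23029.

[TWW] A. Tikuisis, S. White, W. Winter, *Quasidiagonality of nuclear C\*-algebras*, Ann. of Math. 185 (2017).

[Vo] D. Voiculescu, *A note on quasi-diagonal C\*-algebras and homotopy*, Duke Math. J. 62 (1991).
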